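\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,times}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\I}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}

\title[On the Lieb--Thirring inequality with exponent $1/2$]{On the
Lieb--Thirring inequality with exponent $1/2$ for Schr\"odinger operators
with complex potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $-\Delta+V$ with a complex potential in dimension $d\ge3$. We
show that the sum of the numbers $|\lambda_j|^{1/2}$ is not bounded by a
multiple of $\int|V|^{(d+1)/2}dx$, even if only negative eigenvalues are
counted. Thus the conjecture of Frank, Laptev, Lieb and Seiringer is false
at the critical exponent $\gamma=1/2$.
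\end{abstract}

\section{Introduction}

Let $V:\R^d\to\C$ be bounded and compactly supported, and let
$$
H_V=-\Delta+V
$$
act in $L^2(\R^d)$. We write $\lambda_j$ for its eigenvalues in
$\C\setminus[0,\infty)$, repeated according to algebraic multiplicity. For
$d\ge2$, each of them obeys
$$
|\lambda_j|^{1/2}\le C\int|V|^{(d+1)/2}dx .
$$
This is proved in \cite{F}. The corresponding bound with an exponent larger
than $1/2$ is false \cite{BC}, so that $1/2$ is the critical value.

Sums of eigenvalues are the subject of \cite{FLLS}. It is shown there that,
for $t>0$,
\begin{equation}\label{LT}
\sum_{|\Im\lambda_j|\ge t\,\Re\lambda_j}|\lambda_j|^\gamma
\le C_{\gamma,d,t}\int|V|^{\gamma+d/2}dx,\qquad\gamma\ge1,
\end{equation}
and it is conjectured that \eqref{LT} holds for every $\gamma$ allowed for
real potentials. The problem is raised again, in an averaged form, as
Question~1 of \cite{CF}.

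The article \cite{S} reaches $\gamma=1/2$ on the half-line. It uses a trace
formula to estimate $\sum|\Im\sqrt{\lambda_j}|$ by weighted $L^1$-norms of
$V$. The weight cannot be dropped \cite{GS}. In higher dimensions, the known
estimates of this kind \cite{FS} contain a power of the integral of the
potential that is greater than one.

Lastly, we need a result of \cite{BPS}, sharpened in \cite{BP}. Let
$d\ge2$, $p>d/2$ and $V_h=ih\chi_{\{|x|<1\}}$. Then the eigenvalues of
$H_{V_h}$ satisfy
\begin{equation}\label{BPS}
\Bigl(\int|V_h|^pdx\Bigr)^{-1}\sum_j
\frac{{\rm dist}(\lambda_j,[0,\infty))^p}{|\lambda_j|^{d/2}}
\to\infty\qquad\text{as }h\to\infty .
\end{equation}
The eigenvalues responsible for this lie at small angles to the positive
half-line, so \eqref{BPS} does not contradict \eqref{LT}.

\bigskip

We show that such eigenvalues can be exchanged for negative ones.

\begin{theorem}\label{main}
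Let $d\ge3$. For every $A>0$ there is a bounded compactly supported
$V:\R^d\to\C$ such that $H_V$ has distinct negative eigenvalues
$\zeta_1,\dots,\zeta_m$ with
$$
\sum_{j=1}^m|\zeta_j|^{1/2}>A\int_{\R^d}|V(x)|^{(d+1)/2}dx .
$$
\end{theorem}

Hence, for $\gamma=1/2$ and $d\ge3$, the inequality \eqref{LT} fails for
every $t$, and Question~1 of \cite{CF} has a negative answer. Our proof does
not cover $d=2$, because it requires $N$ well separated points on a sphere
of radius $o(N)$.

The idea comes from the sum rule of \cite{S}. There the zeros
$k_j=\sqrt{\lambda_j}$ of the perturbation determinant are collected in a
Blaschke product, and $\sum\Im k_j$ is recovered from boundary values. Such
a formula does not change when one family of zeros is replaced by another
with the same sum. We therefore use it in reverse. We form a product
$\Theta$ whose poles are eigenvalues near $[0,\infty)$, whose zeros are
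negative, and whose modulus is roughly one far from both. Then we tune the
potential until the zeros of $\Theta$ become eigenvalues. Several of the
tools are classical: rational interpolation with poles distributed by
harmonic measure \cite{W}, pole placement by feedback in control theory,
zero-range potentials with internal structure \cite{P}, and the Foldy--Lax
multiple scattering series.

\section{Proof of Theorem~\ref{main}}

{\it 1.} We begin with notation. A {\it potential} is a bounded function
with compact support. Its {\it cost} is $\I(U)=\int|U|^qdx$, where
$q=(d+1)/2$. The dilation $U_t(x)=t^2U(tx)$ multiplies the eigenvalues by
$t^2$ and the cost by $t$. ``Simple'' means algebraically simple.

For $z\notin[0,\infty)$, let $\kappa=\sqrt{-z}$ with $\Re\kappa>0$, and let
$G_z(x-y)$ be the kernel of $R_0(z)=(-\Delta-z)^{-1}$. Put
$g(r)=r^{-(d-1)/2}e^{-r\Re\kappa}$. Locally uniformly in $z$,
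\begin{equation}\label{G}
G_z(x)=C(z)|x|^{-(d-1)/2}e^{-\kappa|x|}\bigl(1+O(|x|^{-1})\bigr),
\qquad C(z)\ne0 .
\end{equation}
An {\it incident wave} is a solution of $-\Delta v=zv$ in a ball containing
the support of $U$. It produces the {\it scattered wave}
$$
-(H_U-z)^{-1}Uv=-R_0(z)T(z)v,\qquad T(z)=U-U(H_U-z)^{-1}U .
$$
Let $\lambda$ be a simple eigenvalue. Since $H_U$ is equal to its transpose,
the eigenfunction can be normalized by $\int\phi^2dx=1$. The polar part of
$T(z)$ at $\lambda$ is then
\begin{equation}\label{polar}
v\mapsto\frac{U\phi}{z-\lambda}\int U\phi\,v\,dx .
\end{equation}
For $|\omega|=1$, put
$c(\omega)=\int U\phi\,e^{-\sqrt{-\lambda}\,\omega\cdot x}dx$. We have
$\phi(-r\omega)=-G_\lambda(r\omega)(c(\omega)+o(1))$ as $r\to\infty$. The
function $c$ is analytic on the sphere. It is not identically zero.
Otherwise, expansion in spherical harmonics would give $\phi=0$ outside a
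ball, and unique continuation would give $\phi=0$. We call $c=c(e_1)$ the
{\it amplitude} of $\lambda$.

Let $\Sigma=\{z\ne0:\ \vartheta_0\le\arg z\le2\pi-\vartheta_0\}$, where
$\vartheta_0>0$ is chosen in the next lemma. A {\it resonator} is a
potential that has finitely many eigenvalues in $\Sigma$, all of which are
interior to $\Sigma$, simple, and of non-zero amplitude. Its eigenvalues
outside $\Sigma$ will be ignored.

\bigskip

{\it 2.} We need three facts about resonators.

\begin{lemma}\label{cheap}
For every $A>0$ there are $0<\vartheta_0<\tau<\pi/2$ and a resonator $U$
with eigenvalues $\mu_1,\dots,\mu_P$ (and possibly others) such that
$$
\tau<\arg\mu_i<2\pi/3,\qquad \tau\sum_i|\mu_i|^{1/2}>A\,\I(U).
$$
\end{lemma}

\begin{proof}
The eigenvalues of $H_{V_h}$ have arguments in $(0,\pi/2]$. Put
$S(\tau)=\sum_{\arg\lambda_j>\tau}|\lambda_j|^{1/2}$. For $p=q$, the sum in
\eqref{BPS} is
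$$
\sum_j(\sin\arg\lambda_j)^q|\lambda_j|^{1/2}
\le q\int_0^{\pi/2}\tau^{q-1}S(\tau)\,d\tau .
$$
Since $q>1$, there are $h$ and $\tau$ with $\tau S(\tau)>A\I(V_h)$. Finitely
many eigenvalues suffice for this inequality. So the required estimate
holds, with multiplicities, for every $U$ that is supported in the unit
ball $B$ and close to $V_h$ in $L^\infty$.

As an operator in $L^2(B)$, $UR_0(z)$ is compact and norm continuous at
$z=0$. Multiplying $V_h$ by a number close to $1$, we make $1+UR_0(0)$
invertible. Choose $\vartheta_0<\tau$ so that no eigenvalue lies on
$\partial\Sigma$. Then $\Sigma$ contains finitely many eigenvalues, and
their total multiplicity is constant near $U$. In a small open
neighbourhood, pick a potential with the largest number of distinct
eigenvalues in $\Sigma$, and call it $U$ again.

Let $\lambda\in\Sigma$ be an eigenvalue of multiplicity $m$. It does not
split under small perturbations $W$ supported in $B$. Hence, near $\lambda$,
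the determinant $\det_d(1+(U+W)R_0(z))$ equals $(z-\lambda(W))^m$ times a
non-vanishing holomorphic function. Take the mixed derivative of its
logarithm in two directions $W,W'$ with disjoint supports. If $R(x,y;z)$ is
the resolvent kernel of $H_U$, we obtain
$$
\iint W(x)W'(y)R(x,y;z)^2dx\,dy
=\frac{m\,\lambda'(W)\lambda'(W')}{(z-\lambda)^2}+O(|z-\lambda|^{-1}).
$$
The leading Laurent coefficient of $R$ is an eigenfunction in each variable,
so it does not vanish identically on $B\times B$. Therefore the pole of $R$
is simple. Let $\Pi$ be the continuous kernel of the Riesz projection. Since
$m\lambda'(W)=\int W(x)\Pi(x,x)dx$, we get
$m\Pi(x,y)^2=\Pi(x,x)\Pi(y,y)$ on $B\times B$. If $m>1$, setting $x=y$ gives
$\Pi(x,x)=0$, and then $\Pi=0$ on $B\times B$. Thus $m=1$. Finally, a
rotation of $U$ makes all the amplitudes non-zero.
\end{proof}

\begin{lemma}\label{one}
Let $\vartheta_0<\vartheta<\pi$. There are resonators $U^\theta$,
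$\vartheta\le\theta\le2\pi-\vartheta$, supported in one ball and continuous
in $L^\infty$, such that $e^{i\theta}$ is the only eigenvalue of $U^\theta$
in $\Sigma$.
\end{lemma}

\begin{proof}
Consider $-\beta\chi_B$ with complex $\beta$ near the critical coupling
$\beta_0$, at which the first negative eigenvalue appears. On the orthogonal
complement of the radial functions, the numerical range lies in a thin
sector around $[0,\infty)$. So all eigenvalues in $\Sigma$ are radial. They
are $O(\beta-\beta_0)$, since $-\Delta-\beta_0\chi_B\ge0$. With $k=d/2-1$
and $s^2=\beta+z$, they are the roots of
$$
-sJ_{k-1}(s)/J_k(s)=\kappa K_{k-1}(\kappa)/K_k(\kappa).
$$
As a function of $s^2$, the left side has a simple zero at $\beta_0$ with
positive derivative. So the equation takes the form
$\beta-\beta_0=\Gamma(z)$. As $z\to0$, the function $\Gamma$ is asymptotic
to a positive multiple of $\kappa$ if $d=3$, of $\kappa^2\log(1/|\kappa|)$
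if $d=4$, and of $\kappa^2$ if $d\ge5$.

Put $\beta=\beta_0+\Gamma(\epsilon e^{i\theta})$. Then all roots have
modulus comparable to $\epsilon$. As $\epsilon\to0$, the quotient
$\Gamma(\epsilon z)/\Gamma(-\epsilon)$ tends locally uniformly to $\kappa$
or $\kappa^2$, which are injective on $\C\setminus[0,\infty)$. By Hurwitz's
theorem, for small $\epsilon$ there is only one root in $\Sigma$, and it is
simple. The function $c(\omega)$ is constant, hence non-zero. It remains to
dilate.
\end{proof}

\begin{lemma}\label{control}
Let $U$ be a resonator with eigenvalues $\lambda_i$ and amplitudes $c_i$.
Let $K\subset\Sigma$ be a compact set containing all $\lambda_i$ in its
interior. Then there are $r_*\in(0,1/2]$ and a holomorphic family
$U(s,\sigma)$, $|s_i|,|\sigma_i|\le r_*$, supported in one ball, with the
following properties. The eigenvalues in $K$ are $\lambda_i+s_i$, their
squared amplitudes are $(1+\sigma_i)c_i^2$, the cost is at most $2\I(U)$,
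and $T(z)$ minus its polar parts is uniformly bounded on $K$.
\end{lemma}

\begin{proof}
Let $\kappa_i=\sqrt{-\lambda_i}$ and $e_z=e^{-\kappa x_1}$. The function
$\int e_zT(z)e_z\,dx$ has residue $c_i^2$ at $\lambda_i$. Its derivative
with respect to $U$ in a direction $W$ is $\int W\psi_z^2dx$, where
$$
\psi_z=e_z-R_0(z)T(z)e_z=\frac{c_i\phi_i}{z-\lambda_i}+\psi_i+O(z-\lambda_i).
$$
So the derivatives of $\lambda_i$ and $c_i^2$ are $\int W\phi_i^2dx$ and
$2c_i\int W\phi_i\psi_i\,dx$. Along a generic ray $x=r\omega$, the functions
$\phi_i^2$ and $\phi_i\psi_i$ are asymptotic to non-zero multiples of
$$
r^{1-d}e^{-2\kappa_ir}\qquad\text{and}\qquad
r^{(1-d)/2}e^{-(1+\omega_1)\kappa_ir},
$$
and all these exponents are distinct. Hence the functions are linearly
independent on some ball. The inverse function theorem gives the family, and
the remaining assertions hold after $r_*$ is decreased.
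\end{proof}

By compactness and scaling, $r_*$ and the bounds can be chosen uniformly for
the dilations, with $t$ in a compact subset of $(0,\infty)$, of $U$,
$\overline U$ and the $U^\theta$.

\bigskip

{\it 3.} We next build the element that provides the feedback. Put
$c_d=(d-1)(d-3)/4$. A {\it source of radius} $r_0<1/4$ is a radial potential
$Q$ supported in $|x|\le r_0$ and satisfying
$$
\Re Q\ge-(c_d+\tfrac32)|x|^{-2},\qquad|\Im Q|\le\eps_0|x|^{-2}.
$$
On functions orthogonal to the radial ones, Hardy's constant is
$d^2/4\ge c_d+9/4$. We fix $\eps_0\le1/2$ so small that the numerical range
of $H_Q$ on this subspace lies in $|\arg z|\le\vartheta_0/2$. On this
subspace the resolvent is then bounded from $H^{-1}$ to $H^1$, uniformly in
$Q$ and locally uniformly in $z\in\Sigma$.

Let $v$ be the non-radial part of an incident wave that is bounded by $1$ in
$B$. Then $|v|\le C|x|$ and $|\nabla v|\le C$ near the origin. Let $\chi$ be
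a cut-off at scale $r_0$ equal to $1$ on the support of $Q$. The wave
scattered from $v$ is $-\chi v-(H_Q-z)^{-1}[\Delta,\chi]v$. By Hardy's
inequality, $\|[\Delta,\chi]v\|_{H^{-1}}\le Cr_0^{d/2}$. So this wave is
$O(r_0^{d/2})$ in $L^2$, and by Green's formula it is bounded by
\begin{equation}\label{nonrad}
Cr_0^{d/2}g(|x|),\qquad|x|\ge2,
\end{equation}
with $C$ independent of $Q$.

Let $E_z$ be the radial solution of $-\Delta v=zv$ with $E_z(0)=1$. Define
$a_Q(z)$ by requiring that the regular radial solution of $H_Qu=zu$ be
proportional to $G_z+a_Q(z)E_z$ for $|x|>r_0$. The radial part of the wave
scattered from $v$ is then $v(0)G_z/a_Q(z)$ for $|x|>r_0$.

\begin{lemma}\label{source}
Let $K',K''\subset\Sigma$ be closed Jordan domains, with $K'$ in the
interior of $K''$. Let $\mathcal B$ be a closed ball in the space of
functions continuous on $K''$ and holomorphic inside. If $r_0$ is small
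enough, then for every $\eps_1>0$ there is a bounded continuous map
$a\mapsto Q[a]$ from $\mathcal B$ to $L^\infty$, whose values are sources of
radius $r_0$, such that $|a_{Q[a]}-a|\le\eps_1$ on $K'$.
\end{lemma}

\begin{proof}
Multiplication by $r^{(d-1)/2}$ turns the radial equation into
$-u''+\widetilde Qu=zu$, where $\widetilde Q=Q+c_dr^{-2}$. We shall take
$\widetilde Q=0$ on an interval $(r_h,r_0)$, where $r_h\to0$.

Given $a\in\mathcal B$, solve $-u''=zu$ on $[0,r_0]$ with the Cauchy data of
$r^{(d-1)/2}(G_z+aE_z)$ at $r_0$. As $r_0\to0$, we have
$u(0)/u(r_0)\to(d-1)/2$ uniformly. So, for small $r_0$, the function
$u'(0)/u(0)$ is holomorphic and bounded on $K''$ and depends continuously on
$a$. By Runge's theorem, one bounded linear operator approximates all these
functions on $K'$, to any prescribed accuracy, by polynomials $p$ of some
degree less than $n$, $n\ge2$. Conversely, $a$ is a M\"obius function of
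$u'(0)/u(0)$. It therefore suffices to arrange that $u'(r_h)/u(r_h)$ tend to
$p(z)$ on $K'$, uniformly for $p$ in a bounded set.

We first work at unit scale. Choose $1=r_1<r_1'<\dots<r_n<r_n'$ with
$r_j'=e^{2\pi/\sqrt3}r_j$. Put $Q=\Lambda^2$ for $r<1$,
$\widetilde Q=(\beta_j-1)r^{-2}$ on $[r_j,r_j']$, and
$\widetilde Q=\Lambda^2$ elsewhere. For $r>r_n'$, the regular solution is
$$
u=\alpha_+e^{m(r-r_n')}+\alpha_-e^{-m(r-r_n')},\qquad m=\sqrt{\Lambda^2-z}.
$$
Let $d_j(z,\beta_j)$ be the value at $r_j'$ of the solution with Cauchy data
$(0,1)$ at $r_j$. The transfer matrix across a barrier of length $l$,
divided by $me^{ml}/2$, tends to the map $(u,u')\mapsto(0,u)$ as
$\Lambda\to\infty$. Hence $\alpha_+$, divided by a non-vanishing holomorphic
factor, tends to $\prod_jd_j(z,\beta_j)$ locally uniformly.

The solution $\sqrt r\sin\bigl(\frac{\sqrt3}2\log(r/r_j)\bigr)$ shows that
$d_j(0,0)=0$. This zero is simple in each variable. So the map sending
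$\beta\in\C^n$ to the first $n$ Taylor coefficients of $\prod d_j$ at $z=0$
has an isolated zero at $\beta=0$. By Rouch\'e's theorem in $\C^n$, for
large $\Lambda$ there is $\beta$ with $|\beta_j|<\eps_0$ and
$\alpha_+=O(z^n)$. Fix these $\Lambda$ and $\beta$. Then $\alpha_-(0)\ne0$,
and $\Xi=\alpha_+/\alpha_-$ is $O(z^n)$.

Now add a radial perturbation $W$ supported in $r<1$. The derivative of
$\Xi$ in the direction $W$ is $(2m\alpha_-^2)^{-1}\int Wu^2dr$. Normalize
$u\sim r^{(d-1)/2}$ at $r=0$. The $j$-th Taylor coefficient of $u^2$ in $z$
behaves like a non-zero multiple of $r^{d-1+2j}$, so these coefficients are
linearly independent. Consequently, the first $n$ Taylor coefficients of
$\Xi$ can be given any small values by a small $W$ that depends continuously
on them. For small $h$, we can thus arrange that
$$
\Xi(h^2z)=h^{2n-2}\bigl(1+2hp(z)/\Lambda\bigr)+O(h^{2n}),\qquad z\in K'.
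$$
Define $l$ by $e^{-2\Lambda l}=h^{2n-2}$, and let $r_h=h(r_n'+l)$. For
$r<r_h$, use the dilated potential $h^{-2}(Q+W)(x/h)$. With $\Xi$ and $m$
evaluated at $h^2z$,
$$
\frac{u'(r_h)}{u(r_h)}=\frac mh\cdot\frac{\Xi e^{2ml}-1}{\Xi e^{2ml}+1}
=p(z)+O(h\log(1/h)).
$$
The inequalities defining a source are invariant under dilation, so they
hold.
\end{proof}

\bigskip

{\it 4.} Fix $A$ and the objects of Lemma~\ref{cheap}. We now choose the
eigenvalues that will be moved. For a large $L$, let $\nu_i$ be the harmonic
measure, at the point $-|\mu_i|$, of the domain
$$
\Omega_i=\{z:\ L^{-2}<|z/\mu_i|<L^2,\ \ \arg\mu_i<\arg z<2\pi-\arg\mu_i\}.
$$
Put $\alpha=\pi/(\pi-\arg\mu_i)$, so that $1+\tau/\pi<\alpha<3$. The map
$(-z/|\mu_i|)^{\alpha/2}$ sends $\Omega_i$ onto a half-annulus. Compare it
with a half-plane. On the sides $z=t^2\mu_i$ and $z=t^2\overline{\mu_i}$, we
get
$$
d\nu_i\le\frac\alpha\pi\,\frac{t^{\alpha-1}dt}{1+t^{2\alpha}}
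\le d\nu:=\min(1,t^{-2-\tau/\pi})\,dt,\qquad L^{-1}\le t\le L .
$$
Comparison with a half-disk shows that $\nu_i$ has bounded density on the
two arcs and gives them mass $O(L^{-1-\tau/\pi})$. Note that
$\int t\,d\nu\le4/\tau$.

Let $N\to\infty$. The {\it main resonators} are the following:
\begin{itemize}
\item the dilations $U_t$ and $\overline U_t$, where $t$ runs over points
that cut $[L^{-1},L]$ into pieces of $\nu$-measure $1/N$;
\item for each $i$, dilations of the $U^\theta$ (with $\vartheta=\tau$)
whose eigenvalues cut the arcs of $\partial\Omega_i$ into pieces of
$\nu_i$-measure $1/N$.
\end{itemize}
There are $O(N)$ of them. Moving their parameters one after another by
$o(1/N)$, we make all their eigenvalues $N^{-3}$-separated. The second group
costs $O(NL^{-\tau/\pi})$, with a constant independent of $L$. Fix $L$ so
large that, for large $N$,
\begin{equation}\label{cost}
\text{the total cost of the main resonators is at most }9N\I(U)/\tau,
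\end{equation}
and so that none of the points $-|\mu_i|$ lies on
$\bigcup_j\partial\Omega_j$.

Since $\nu_i\le\nu$ on the sides, we can select disjoint sets
$Z_i\subset\partial\Omega_i$ of these eigenvalues with
$N^{-1}\sum_{w\in Z_i}\delta_w\to\nu_i$. Choose disjoint sets $Z_i'$ of
negative numbers with $\#Z_i'=\#Z_i=N+o(N)$. We take them within $o(1)$ of
$-|\mu_i|$ and at distance at least $N^{-3}$ from all eigenvalues of the
main resonators. Put
$$
\Theta(z)=\prod_i\Bigl(\prod_{\zeta\in Z_i'}(z-\zeta)\Big/
\prod_{w\in Z_i}(z-w)\Bigr).
$$
The sum rule that we use is the Poisson--Jensen formula:
$$
\log\bigl|z+|\mu_i|\bigr|\le\int\log|z-w|\,d\nu_i(w),
$$
with equality for $z\notin\overline{\Omega_i}$. A disk of radius $r$
contains $O(1+Nr)$ poles of $\Theta$, and the poles are $N^{-3}$-separated.
So the poles within distance $r$ of a given pole contribute
$O(\log N+Nr\log(1/r))$ to the logarithm of its residue. Weak convergence
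handles the others. It follows that
\begin{equation}\label{Theta}
|{\rm res}_w\Theta|\le e^{o(N)}\ \ \text{at all poles},\qquad
\log|\Theta(z)|=o(N),
\end{equation}
the latter uniformly on compact sets disjoint from
$\bigcup\overline{\Omega_i}$.

\bigskip

{\it 5.} Distant resonators can only produce small residues. This step
provides such smallness.

Let $\psi$ map the unit disk conformally onto a relatively compact subdomain
of the interior of $\Sigma$, and put $K(\rho)=\psi(\{|w|\le\rho\})$. Choose
$\psi$ and $\rho_0<\rho_1<\rho_2<\rho_3<1$, independent of $N$, so that the
interior of $K(\rho_0)$ contains all $\overline{\Omega_i}$ and all
eigenvalues of $U_t$ and $\overline U_t$ for $L^{-1}\le t\le L$. Write
$K_j=K(\rho_j)$. On $K_3$ we have $\Re\kappa\ge\eta>0$. Fix $\gamma>0$ with
$\rho_1e^{-9\gamma}>\rho_0$.

Given integers $n_0<n_1$, put $\gamma_n=\gamma/n^2$ for $n_0\le n<n_1$, and
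$\gamma_{n_1}=\gamma$. Let $\varrho_{n_0}=\rho_1$ and
$\varrho_{n+1}=\varrho_ne^{-3\gamma_n}$, so that $\varrho_{n_1+1}>\rho_0$.
For $n_0\le n\le n_1$, the {\it resonators of level} $n$ are $2^n$
resonators with one eigenvalue each, obtained from Lemma~\ref{one} by
dilation. Their eigenvalues are $\psi(w_{nj})$, where
$$
w_{nj}=\varrho_ne^{-\gamma_n}e^{2\pi ij/2^n},\qquad1\le j\le2^n .
$$
All these levels together cost $O(2^{n_1})$. We put $N=M2^{n_1}$, where the
constant $M$ is so large that this cost is at most $N\I(U)/\tau$. The main
resonators form level $n_1+1$. Thus each level $n$ has $O(2^n)$ resonators.

\begin{lemma}\label{interp}
Let $n_0$ be large, and let $n_1$ be large depending on $n_0$. There is a
linear map $f\mapsto r_f$, defined for $f$ continuous on $K_1$ and
holomorphic inside, with the following properties. The function $r_f$ is
rational and vanishes at infinity. Its poles are simple and are eigenvalues
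of the resonators. One has $r_f=f$ on $\bigcup Z_i'$. If $|f|\le\eps_1$ on
$K_1$, then the residues of $r_f$ are at most $C\eps_1$ at level $n_0$, and
at most $\eps_1\exp(-2^{4n/5})$ at every level $n>n_0$.
\end{lemma}

\begin{proof}
Put $f_{n_0}=f$. Suppose that $f_n$ is holomorphic in $K(\varrho_n)$, and
let $\|f_n\|$ be its supremum there. Define
$$
r_n(z)=2^{-n}\sum_j
\frac{f_n(\psi(w_{nj}))\,\psi'(w_{nj})\,w_{nj}}{\psi(w_{nj})-z},
\qquad f_{n+1}=f_n-r_n .
$$
The residues of $r_n$ are $O(\|f_n\|)$. The sum is the trapezoidal rule for
Cauchy's integral. For $z\in K(\varrho_{n+1})$, the integrand is holomorphic
and $O(\|f_n\|/\gamma_n)$ in the annulus
$\varrho_ne^{-2\gamma_n}<|w|<\varrho_n$. Its Laurent series gives
$$
\|f_{n+1}\|\le\frac{C\|f_n\|}{\gamma_n(e^{2^n\gamma_n}-1)}
\le e^{-2^{n-1}\gamma_n}\|f_n\| .
$$
This proves the bounds for $n\le n_1$. It also shows that $F=f_{n_1+1}$ is
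at most $\eps_1e^{-\gamma N/(2M)}$ on $K_0$. Now use Hermite's formula
$$
r(z)=\frac1{2\pi i}\int_{\partial K_0}
\Bigl(1-\frac{\Theta(z)}{\Theta(w)}\Bigr)\frac{F(w)}{w-z}\,dw .
$$
This function is rational, vanishes at infinity, has poles only at the poles
of $\Theta$, and equals $F$ at the zeros of $\Theta$. By \eqref{Theta}, its
residues are at most $\eps_1e^{-\gamma N/(2M)+o(N)}$. Take
$r_f=r+\sum r_n$.
\end{proof}

\bigskip

{\it 6.} Let us assemble the potential. The remaining parameters are chosen
in the order
$$
\eps,\quad b,\quad r_0,\quad n_0,\quad\eps_1,\quad n_1 .
$$
Here $\eps$ is small compared with the number $r_*$ of Lemma~\ref{control}
for $K=K_3$, and $b\ge2$ satisfies $e^{-\eta b}\le\eps$. Constants $C$ and
$O$-terms are independent of all six parameters. Constants $C_b$ may depend
on $\eps$ and $b$.

Put $\ell_n=2^{n/8}$. On the sphere of radius $2^{3n/4}$, take a cap of
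angular radius $n^{-3}$. Its centre lies in a fixed half-plane bounded by
the $x_1$-axis, at angle $1/n$ from $e_1$. Since $d\ge3$, the cap contains
at least $2^{5n/4}n^{-6}/C$ points that are $\ell_n$-separated. Assign one
such point $y$ to each resonator of level $n$. Translate the resonator to
$y$, rotating it so that $e_1$ goes to $y/|y|$. Place a second copy at $-y$,
reflected through the origin. Any two distinct centres $y,y'$, with $y$ of
level $n$, satisfy
\begin{equation}\label{excess}
|y|+|y-y'|-|y'|\ge\ell_n
\end{equation}
if $n_0$ is large. This is clear if $y'$ has level at most $n$. Otherwise,
the angle $\varphi$ between $y$ and $y'$ is at least $1/(2n^2)$, and the
left side is at least $|y|(1-\cos\varphi)$.

Surround each eigenvalue $\lambda$ of level $n$ by the disk $D_\lambda$ of
radius $\delta_n=2^{-4n}$. The closed disks are disjoint, lie inside $K_1$,
and miss $\bigcup Z_i'$. To each $\lambda$ we attach three complex
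parameters $\sigma,\xi^+,\xi^-$ of modulus at most $r_*$. Using
Lemma~\ref{control}, we deform the copies at $\pm y$ so that $\lambda$
becomes $\lambda^\pm=\lambda+\delta_n\xi^\pm$, with amplitudes $c^\pm$ given
by
$$
(c^+)^2=(1+\sigma)c^2,\qquad(c^-)^2=c^2 .
$$

Finally, place sources $Q^\pm$ of radius $r_0$ at $y_\pm=\pm be_1$. By
Lemma~\ref{source}, we can fix $Q^-$ so that
\begin{equation}\label{phase}
|G_z(2be_1)/a_{Q^-}(z)-i|\le\eps,\qquad z\in K_3 .
\end{equation}
We take $Q^+=Q[a]$ from the same lemma, with $K'=K_1$ and $K''=K_2$. Here
$a$ ranges over a ball $\mathcal B$ centred at $0$, whose radius is
specified below. Let $V$ be the sum of the two sources and all the deformed
resonators.

We describe scattering by words. The {\it letters} are the resonators, the
non-radial parts of the two sources, and the radial part of $Q^-$. The last
letter is denoted by $*$. The radial part of $Q^+$ is not a letter. A letter
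acts by taking an incident wave to its scattered wave. In a word,
consecutive letters have different centres. A word leading from one centre
to another must not begin at the first or end at the second.

Let $z\in K_3$ lie outside the open disks. A letter with centre $y_\alpha$
turns a wave bounded by $1$ in its ball into a wave bounded by
$m_\alpha g(|y_\alpha-y_\beta|)$ in the ball at any other centre $y_\beta$.
Here $m_\alpha=C/\delta_n$ for a resonator of level $n$, and $m_*=C_b$. For
the non-radial parts, $m_\alpha=Cr_0^{d/2}$ by \eqref{nonrad}. It follows
from \eqref{excess} that
\begin{equation}\label{step}
g(|y_\alpha|)\,m_\alpha\,g(|y_\alpha-y_\beta|)
\le\theta_\alpha\,g(|y_\beta|),
\end{equation}
where $\theta_\alpha=C_bm_\alpha e^{-\eta\ell_n}$ for a resonator of level
$n$, and $\theta_\alpha=C_bm_\alpha$ for the other three letters. The sum
$$
\theta=\sum_{\alpha\ne*}\theta_\alpha
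\le C_b\Bigl(r_0^{d/2}+\sum_{n\ge n_0}2^{5n}e^{-\eta\ell_n}\Bigr)
$$
is as small as we like if $r_0$ is small and $n_0$ is large. The letter $*$
never occurs twice in a row. Therefore \eqref{step} shows that all sums over
words converge geometrically. Moreover, the words from $y_+$ to $y_\beta$
that contain a letter other than $*$ contribute at most
$C_b\theta g(|y_\beta|)$. The same bound holds for words from $y_\beta$ to
$y_+$, since the majorants are unchanged by reversal.

Apply all non-empty words from $y_+$ to $y_+$ to the wave
$G_z(\cdot-y_+)$. Let $\cR(z)$ be the sum of the resulting values at $y_+$.
Then
\begin{equation}\label{eig}
a_{Q^+}(z)=\cR(z)\quad\Longrightarrow\quad z\text{ is an eigenvalue of }H_V .
\end{equation}
Indeed, add $G_z(\cdot-y_+)$ to all the scattered waves that it generates.
Just outside the support of $Q^+$, the radial part of the sum about $y_+$ is
$G_z+\cR(z)E_z$. If $a_{Q^+}=\cR$, it continues inside as the regular
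solution. This gives a non-zero, exponentially decaying solution of
$H_Vu=zu$.

For small $\theta$ we have $|\cR|\le2|G_z(2be_1)|+1\le C$. Hence
$$
\cR_0(z)=\frac1{2\pi i}\int_{\partial K_3}\frac{\cR(w)}{w-z}\,dw
$$
is bounded on a fixed neighbourhood of $K_2$ by a constant $C$. We take the
radius of $\mathcal B$ larger than this constant.

\bigskip

{\it 7.} We now examine $\cR$ near an eigenvalue $\lambda$ of level $n$,
whose resonator is placed at $\pm y$. Write $\delta=\delta_n$. Split the
polar parts \eqref{polar} at $\lambda^\pm$ off the two corresponding
letters. Without these two terms, the estimates of step~6 hold in the whole
closed disk $D_\lambda$, and the series defines a holomorphic function
$\cR_1$ there. Grouping words by the occurrences of the two polar parts, we
get, on $\partial D_\lambda$,
\begin{equation}\label{schur}
\cR=\cR_1+u^{T}\bigl({\rm diag}(z-\lambda^+,z-\lambda^-)-S\bigr)^{-1}v .
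\end{equation}
Here $u$, $v$ and $S$ are sums over words without the polar parts, so they
are holomorphic in $D_\lambda$. The entries $v^\pm$ are the functionals
$\int U\phi\,(\cdot)\,dx$ of the two copies, applied to the waves that
originate from $G_z(\cdot-y_+)$. The entries $u^\pm$ are the values at $y_+$
of the waves that originate from the functions $-R_0(z)U\phi$ of the two
copies. The $2\times2$ matrix $S$ consists of the same functionals applied
to the latter waves.

By \eqref{step}, $\|S\|\le C_be^{-\eta\ell_n}\le\eps\delta$. So the
determinant $\Delta_\lambda(z)$ of the matrix being inverted has exactly two
zeros in $D_\lambda$, counted with multiplicity. Formula \eqref{schur}
continues $\cR$ meromorphically to $D_\lambda$, and $\Delta_\lambda\cR$ is
holomorphic there.

Put $\mathcal G=G_\lambda(y-y_+)$. In $u$ and $v$, the words containing a
letter other than $*$ contribute $O(\eps|\mathcal G|)$ if $\theta$ is small.
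Only the empty word and the word $*$ remain. For the copy at $y$, the empty
word dominates. For the copy at $-y$, the word $*$ dominates, and it carries
the factor $i$ by \eqref{phase}. In both cases the other word is smaller by
a factor $O(e^{-\eta b})$. Since $\delta|y|$ and $b/|y|$ are small,
\eqref{G} gives
$$
v^+\approx\mathcal Gc^+,\quad u^+\approx-\mathcal Gc^+,\quad
v^-\approx i\mathcal Gc^-,\quad u^-\approx-i\mathcal Gc^-,
$$
with errors $O(\eps|\mathcal G|)$. Put $\Gamma_\lambda=-\mathcal G^2c^2$ and
$\xi=(z-\lambda)/\delta$. On $\partial D_\lambda$ we obtain
\begin{equation}\label{model}
\cR-\cR_1=\frac{\Gamma_\lambda}\delta
\Bigl(\frac{1+\sigma}{\xi-\xi^+}-\frac1{\xi-\xi^-}+O(\eps)\Bigr),
\qquad|\Gamma_\lambda|\ge\exp(-C2^{3n/4}).
\end{equation}
Thus the two copies nearly cancel each other. This is the purpose of the
second source.

\bigskip

{\it 8.} Put $f=a_{Q[a]}-a$, so that $|f|\le\eps_1$ on $K_1$. Consider the
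following system for $a\in\mathcal B$ and all the triples
$(\sigma,\xi^+,\xi^-)$:
\begin{equation}\label{system}
\begin{gathered}
a=\cR_0,\qquad
\frac1{2\pi i}\int_{\partial D_\lambda}\cR\,dz={\rm res}_\lambda r_f,\\
\frac1{2\pi i}\int_{\partial D_\lambda}(z-\lambda)\cR\,dz=0,\qquad
\Delta_\lambda(\lambda)=0\qquad\text{for all }\lambda .
\end{gathered}
\end{equation}
By Lemma~\ref{interp} and \eqref{model}, we have
$|{\rm res}_\lambda r_f|\le\eps|\Gamma_\lambda|$. At the levels $n>n_0$ this
holds because $n_0$ is large. At level $n_0$ it holds by the choice of
$\eps_1\le1$. Divide the three equations belonging to $\lambda$ by
$\Gamma_\lambda$, $\delta\Gamma_\lambda$ and $\delta^2$, respectively. They
become
$$
\bigl(\sigma,\ (1+\sigma)\xi^+-\xi^-,\ \xi^+\xi^-\bigr)+O(\eps)=0,
$$
uniformly in $\lambda$ and in all the unknowns. The polynomial map on the
left vanishes only at the origin, where it has degree $2$. Choose $\eps$ so
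that the error is less than the minimum of its norm on the boundary of the
polydisk of radius $r_*$.

All terms of \eqref{system} depend continuously on the unknowns, and $\cR_0$
takes values in a compact subset of the interior of $\mathcal B$. Multiply
$\cR_0$ and all the errors by a parameter in $[0,1]$. This homotopy has no
zeros on the boundary of the product of $\mathcal B$ and the polydisks. So
the Leray--Schauder degree of \eqref{system} is a power of $2$, and the
system has a solution.

For this solution, $\lambda$ is a zero of $\Delta_\lambda$. Hence
$(z-\lambda)\cR$ has at most one simple pole in $D_\lambda$, and the third
equation removes it. By the second equation, $\cR-r_f$ is holomorphic in
$K_3$. Since $r_f$ vanishes at infinity, Cauchy's formula gives
$\cR-r_f=\cR_0=a$. Therefore
$$
a_{Q^+}-\cR=f-r_f ,
$$
and this function vanishes on $\bigcup Z_i'$. By \eqref{eig}, all points of
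$\bigcup Z_i'$ are eigenvalues of $H_V$. They are distinct and negative, and
$$
\sum_{\zeta\in\bigcup Z_i'}|\zeta|^{1/2}
=\bigl(N+o(N)\bigr)\sum_i|\mu_i|^{1/2}.
$$

Finally, we add up the costs. The cost of the two sources is bounded
independently of $n_1$. Each resonator is used twice, and the deformation at
most doubles its cost. By \eqref{cost} and the choice of $M$,
$$
\I(V)\le41N\,\I(U)/\tau
$$
for large $n_1$. Together with Lemma~\ref{cheap}, this gives
$$
\sum_{\zeta\in\bigcup Z_i'}|\zeta|^{1/2}>\frac A{42}\,\I(V)
$$
for large $n_1$. Since $A$ is arbitrary, the theorem follows. $\qquad\Box$

\begin{thebibliography}{FLLS}

\bibitem[BC]{BC} S. B\"ogli and J.-C. Cuenin, {\it Counterexample to the
Laptev--Safronov conjecture}, Comm. Math. Phys. {\bf 398} (2023).

\bibitem[BP]{BP} S. B\"ogli and S. Petpradittha, {\it Optimal Lieb--Thirring
type inequalities for Schr\"odinger and Jacobi operators with complex
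potentials}, arXiv:2510.02288.

\bibitem[BPS]{BPS} S. B\"ogli, S. Petpradittha and F. \v Stampach, {\it On
Lieb--Thirring inequalities for multidimensional Schr\"odinger operators
with complex potentials} (2025).

\bibitem[CF]{CF} J.-C. Cuenin and R. L. Frank, {\it Open problem: Violation
of locality for Schr\"odinger operators with complex potentials},
arXiv:2409.11285.

\bibitem[F]{F} R. L. Frank, {\it Eigenvalue bounds for Schr\"odinger
operators with complex potentials}, Bull. Lond. Math. Soc. {\bf 43} (2011).

\bibitem[FLLS]{FLLS} R. L. Frank, A. Laptev, E. H. Lieb and R. Seiringer,
{\it Lieb--Thirring inequalities for Schr\"odinger operators with
complex-valued potentials}, Lett. Math. Phys. {\bf 77} (2006).

\bibitem[FS]{FS} R. L. Frank and J. Sabin, {\it Restriction theorems for
orthonormal functions, Strichartz inequalities, and uniform Sobolev
estimates}, Amer. J. Math. {\bf 139} (2017).

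\bibitem[GS]{GS} L. Golinskii and A. Stepanenko, {\it Lieb--Thirring and
Jensen sums for non-self-adjoint Schr\"odinger operators on the half-line},
J. Spectr. Theory {\bf 13} (2023).

\bibitem[P]{P} B. S. Pavlov, {\it The theory of extensions and explicitly
soluble models}, Russian Math. Surveys {\bf 42} (1987).

\bibitem[S]{S} O. Safronov, {\it On a sum rule for Schr\"odinger operators
with complex potentials}, Proc. Amer. Math. Soc. {\bf 138} (2010).

\bibitem[W]{W} J. L. Walsh, {\it Interpolation and approximation by rational
functions in the complex domain}, Amer. Math. Soc. Colloq. Publ. {\bf 20}.

\end{thebibliography}
\end{document}
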